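\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\HN}{\mathcal H_N}
\newcommand{\EN}{\mathcal E_N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Sine}{Sine}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Algebraic random matrix ensembles]
{Bulk universality for algebraic random matrix ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sine process is obtained as the energy-averaged local limit of the
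spectrum for ensembles defined by arbitrary polynomials of bounded degree
in the matrix entries. The polynomials may serve as a potential, or as
$O(N)$ exact constraints. The essential assumption is that the Fisher
information, or the mean curvature, has the same order as for the Gaussian
ensemble, or the sphere. Neither independence, invariance, convexity nor a
small parameter is needed. Fixed trace ensembles of several matrices are
covered whenever their entropy is finite.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Fix $\beta\in\{1,2\}$ and write $\HN$ for the Euclidean space of real
symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices of order
$N$, with $\langle A,B\rangle=\tr AB$. Besides the Euclidean norm $|A|$ we
use the operator norm $\|A\|$ and the normalized Schatten norms
$\|A\|_p=(N^{-1}\tr (A^*A)^{p/2})^{1/p}$. For $H\in\HN$ with eigenvalues
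$\lambda_1,\dots,\lambda_N$ put
\[
m(z)=\frac1N\sum_k\frac1{\lambda_k-z},\qquad
\Xi_N(u)=\sum_k\delta_{N(\lambda_k-u)},\quad u\in\R .
\]
Point configurations carry the vague topology. For the Gaussian orthogonal
and unitary ensembles, $\Xi_N(u)$ converges in law to the sine process whose
intensity is the semicircle density at $u$ \cite{Me}. We denote the sine
process of intensity $\rho\ge0$ by $\Sine_\beta(\rho)$. For $\beta=2$ it is
determinantal with kernel $\sin\pi\rho(x-y)/\pi(x-y)$, and $\Sine_\beta(0)$
is empty. For a bounded continuous function $\Phi$ of a configuration, the
function $\bar\Phi(\rho)=\E\,\Phi(\Sine_\beta(\rho))$ is continuous on
$[0,\infty)$.

We call a sequence of random matrices $H\in\HN$ \emph{universal} if, for
every such $\Phi$, every bounded interval $I$ and every sequence
$\delta_N\to0$ with $N\delta_N\to\infty$,
\begin{equation}\label{univ}
\int_I\bigl[\Phi(\Xi_N(u))-\bar\Phi(\rho_N(u))\bigr]\,du\longrightarrow0
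\quad\text{in probability},
\end{equation}
where $\rho_N(u)=\pi^{-1}\Im m(u+i\delta_N)$. The empirical density $\rho_N$
is used because the ensembles below need not have a limiting density of
states.

The Gaussian ensemble has the largest entropy among the laws with a given
mean of $\tr H^2$. If the value of $\tr H^2$ is fixed instead, one gets the
uniform law on a sphere, for which G\"otze and Gordin \cite{GG} proved the
sine kernel limit. From the maximum entropy point of view \cite{Ba}, nothing
singles out this one quadratic function. Prescribing the means of other
polynomials in the entries leads to a density $e^{-P}$, and prescribing their
values leads to an algebraic variety. Universality suggests that the local
statistics do not depend on these choices. We prove this for polynomials of
bounded degree.

To include models with several matrices, let $\EN=\HN\times\R^{n'}$ and
$n=\dim\EN$. Let $P,Q_1,\dots,Q_r$ be real polynomials on $\EN$, where
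$r\ge0$, and suppose that the gradients $\nabla Q_i$ are linearly independent
at every point of
\[
M=\{x\in\EN: Q_1(x)=\dots=Q_r(x)=0\}.
\]
Let $X$ be a random point of $M$ with law proportional to $e^{-P}d\vol_M$,
and let $H$ be its $\HN$-component. Denote by $\mathbf h$ the mean curvature
vector of $M$, that is, the trace of the second fundamental form. The
\emph{score} of the ensemble is
\[
S=\mathbf h(X)-\nabla_MP(X).
\]
For $r=0$ the number $\E|S|^2$ is the Fisher information. Both for the
Gaussian ensemble with spectrum $[-2,2]$ and for the sphere of radius
$\sqrt N$ it is of order $N^3$. All the data may depend on $N$ in an
arbitrary way.

\begin{theorem}
Fix $D$ and $K$. Suppose that $P,Q_1,\dots,Q_r$ have degree at most $D$, that
$n\le KN^2$, $r\le KN$, and
\begin{equation}\label{bounds}
\E|X|^2\le KN,\qquad \E|S|^2\le KN^3 .
\end{equation}
If $r\ge1$, suppose also that the coefficients of the polynomials are at most
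$e^{o(N)}$ in modulus, and that with probability tending to one the least
singular value of $(\nabla Q_i(X))_{i\le r}$ is at least $e^{-o(N)}$.
Then $H$ is universal.

If, moreover, the empirical spectral measure converges in probability to a
nonrandom measure, then this measure has a density $\rho\in L^3(\R)$, and
\eqref{univ} holds with $\rho$ in place of $\rho_N$.
\end{theorem}

Thus a uniform point of a well-conditioned algebraic manifold has the same
local statistics as a uniform point of the sphere, as soon as their sizes and
mean curvatures are comparable. For ensembles with a density the proof gives
somewhat more.

\begin{corollary}\label{cor1}
Let $n\le KN^2$, and let $X$ have a $C^1$ density $p$ on $\EN$ such that
\eqref{bounds} holds with $S=\nabla\log p(X)$. Then $H$ is universal in each
of the following cases.
\begin{enumerate}
\item[(a)] $\log p$ is a polynomial of degree at most $D$, with arbitrary
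coefficients.
\item[(b)] $p=\Gamma(P_1,\dots,P_k)$ with $k=o(N^2/\log N)$, where the $P_i$
are polynomials of degree at most $D$ with coefficients bounded by $N^K$, and
$\Gamma$ is any $C^1$ function such that $|\nabla\log\Gamma|\le N^K$ at
$(P_i(X))_{i\le k}$ with probability tending to one.
\end{enumerate}
\end{corollary}

For fixed trace ensembles the curvature bound is automatic. Fix $d\ge1$ and
an even $D\ge2$. Put $p_1=x_1^D+\dots+x_d^D$, and let $p_2,\dots,p_r$ be
fixed self-adjoint noncommutative polynomials of degree at most $D$, with real
coefficients if $\beta=1$. We assume that no constraint is redundant, in the
sense that the cyclic gradients of $p_1,\dots,p_r$ are linearly independent
over $\R$.

\begin{corollary}\label{cor2}
Let $(c_N)$ be a bounded sequence in $\R^r$, and let $M$ be the set of
regular points of
\[
\{X\in\HN^d: N^{-1}\tr p_i(X)=c_{N,i},\ 1\le i\le r\}.
\]
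Suppose that $\vol M\ge e^{-KN^2}N^{-n/2}$, where $n=\dim\HN^d$. If
$X=(X_1,\dots,X_d)$ is uniform on $M$, then $X_1$ is universal.
\end{corollary}

The volume condition says that the entropy is finite on the scale of
Voiculescu's free entropy \cite{Vo2}. No equivalent canonical ensemble has to
exist, and phase coexistence and outlying eigenvalues are allowed.

\begin{remark}
Neither the degree bound nor the score bound can be dropped. A quadratic $P$
with huge coefficients confines $H$ to a neighbourhood of any given matrix.
On the other hand, the $N$ equations $\tr H^j=c_j$, $j\le N$, can freeze the
spectrum at the rescaled zeros of a Hermite polynomial, and for this orbit
$\mathbf h=-\beta NH/2$, so that \eqref{bounds} holds. The bound on $k$ in
Corollary \ref{cor1} is optimal up to the logarithm. Indeed, the Gaussian
density multiplied by the discriminant is a function of the $O(N^2)$
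coordinates and satisfies \eqref{bounds}, but its eigenvalues form a log-gas
with parameter $\beta+2$.
\end{remark}

\begin{remark}
The generality is paid for by the average over $u$. We prove nothing at a
fixed energy, nor pointwise convergence of correlation functions. For the
sphere itself the result of \cite{GG} is finer than ours.
\end{remark}

Earlier proofs of bulk universality rely on specific structure. Invariant
ensembles and log-gases are treated in \cite{PS,DKMVZ,BEY,GV}, matrices with
independent entries in \cite{TV,EY}, and entries with decaying correlations in
\cite{EKS}. Fixed trace ensembles of one matrix are studied in
\cite{AV,GG,LZ}. Figalli and Guionnet \cite{FG} obtained universality for
models of several matrices with a small interaction. Corollary \ref{cor1}(a)
covers the potential $N\tr(p_1+q)$ for every self-adjoint $q$ of degree less
than $D$: integration by parts against the field $(X_j^{D-1})_j$ and
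H\"older's inequality bound $\E\|X_j\|_{2D-2}^{2D-2}$, which gives
\eqref{bounds}. Guionnet, Huang and Wang \cite{GHW} recently proved
fixed-energy universality for polynomials of independent Wigner matrices, a
class different from ours.

We identify the limit by the theorem of Bourgade and Huang \cite{BH} that the
loop equations characterize the sine process. The observation that a weak form
of quantum unique ergodicity leads to these equations is due to
\cite{BH,GHW}. In \cite{GHW} this property is deduced from local laws around
the solution of a Dyson equation, which is not available here. Our main step,
Proposition \ref{que}, proves it for all polynomial observables at once, from
an entropy bound alone. It combines a rotation argument in the spirit of
Mermin and Wagner \cite{MW} with differencing as in \cite{Go}, and the
differencing is controlled by entropy inequalities of the kind studied in
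\cite{KM}. Lemmas \ref{cube} and \ref{const} are related to properties of
free Fisher information found by Voiculescu \cite{Vo1} and Dabrowski
\cite{Da}. The use of random Nevanlinna functions follows \cite{AW}, and the
moment estimate in Lemma \ref{limit} is of the type used in \cite{BMP}.

\section{Gaussian smoothing, a loop equation and the sketch of the proof}

We shall show that $H$ is universal whenever $n\le KN^2$ and $X$ comes with a
random vector $S$ and a random orthogonal projection $\Pi$ of rank at most
$r\le KN$ which have the following two properties.

\smallskip\noindent
(H1) The bounds \eqref{bounds} hold, and for every bounded $C^1$ vector field
$V$ on $\EN$ with bounded derivative $V'$,
\[
\E\tr\bigl((1-\Pi)V'(X)\bigr)=-\E\langle S,V(X)\rangle .
\]

\noindent
(H2) There is a set $\mathcal F_N$ of $e^{o(N^2)}$ polynomial vector fields
of degree at most $D$ such that
\[
N^{-3/2}\sup_{v=\Pi v,\ |v|\le N^2}\ \min_{F\in\mathcal F_N}|S+v-F(X)|
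\longrightarrow0\quad\text{in probability}.
\]
If $r\ge1$, the coefficients of these fields are at most $e^{o(N)}$.

\smallskip
In the setting of the Theorem let $\Pi$ project onto the normal space. Then
(H1) is the divergence theorem on $M$. If $r=0$, (H2) holds with
$\mathcal F_N=\{-\nabla P\}$. If $r\ge1$, the vector $S+v+\nabla P(X)$ is
normal. With probability tending to one it therefore equals
$\sum a_i\nabla Q_i(X)$ with $|a_i|\le e^{o(N)}$, for all admissible $v$.
Rounding the $a_i$ to a grid of mesh $e^{-o(N)}$ gives a family of
$e^{o(N)r}=e^{o(N^2)}$ fields. In Corollary \ref{cor1}(b) we take $\Pi=0$ and
round the $k$ numbers $\partial_i\log\Gamma$ to a grid of mesh $N^{-C}$. So
Corollary \ref{cor1} will be proved together with the Theorem.

Below $W,W_0,W_1$ denote standard Gaussian vectors in $\EN$, each independent
of everything introduced before it. We write $J$ for Fisher information and
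$h$ for differential entropy.

\begin{lemma}\label{smooth}
For $\sigma>0$ let $Y=X+\sqrt\sigma\,W$ and $S_\sigma=S-\Pi W/\sqrt\sigma$.
Then $\E\dv V(Y)=-\E\langle S_\sigma,V(Y)\rangle$ for $V$ as in
\textup{(H1)}, and
\[
J(Y)\le\E|S_\sigma|^2\le KN^3+r/\sigma .
\]
\end{lemma}

\begin{proof}
Apply (H1) with $W$ frozen, and add the Gaussian identity
$\sqrt\sigma\,\E\tr(\Pi V'(Y))=\E\langle\Pi W,V(Y)\rangle$. The resulting
formula shows that the logarithmic gradient of the density of $Y$ is
$\E[S_\sigma|Y]$. Finally, $\E\langle S,\Pi W\rangle=0$.
\end{proof}

A pair $(H,T)$ of random elements of $\HN$ will be called
\emph{$K$-regular} if $\E|T|^2\le KN^3$ and
$\E\dv V(H)=-\E\langle T,V(H)\rangle$ for all bounded $C^1$ fields $V$ on
$\HN$ with bounded derivative. For $\tau>0$ let $H^\tau$ and $T^\tau$ be the
$\HN$-components of $Y$ and $S_\sigma$ with $\sigma=\tau/N^2$. By Lemma
\ref{smooth} this pair is $K(1+1/\tau)$-regular.

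For a regular pair, with orthonormal eigenvectors $u_k$ of $H$, put
\[
G(z)=(H-z)^{-1},\qquad f_k=\frac{\langle u_k,Tu_k\rangle}N,\qquad
g(z)=\frac1N\sum_k\frac{f_k}{\lambda_k-z}.
\]
If $\Psi$ is a $C^1$ function of $m(w_1),\dots,m(w_p)$, $w_j\notin\R$, set
\[
\mathcal D_z\Psi=N^{-3}\sum_j\Bigl[\partial_j\Psi\,\tr G(z)G(w_j)^2
+\bar\partial_j\Psi\,\tr G(z)G(\bar w_j)^2\Bigr],
\]
where $\partial_j,\bar\partial_j$ are the Wirtinger derivatives.

\begin{lemma}\label{looplem}
For a regular pair, $z\notin\R$ and Lipschitz $\Psi$ as above,
\begin{equation}\label{loop}
\E\Bigl[\Psi\Bigl(\frac\beta2m(z)^2+\Bigl(1-\frac\beta2\Bigr)\frac{m'(z)}N
-g(z)\Bigr)+\mathcal D_z\Psi\Bigr]=0 .
\end{equation}
\end{lemma}

\begin{proof}
The divergence of a field $\varphi(H)$ equals
$\sum_k\varphi'(\lambda_k)+\beta\sum_{k<l}
\frac{\varphi(\lambda_k)-\varphi(\lambda_l)}{\lambda_k-\lambda_l}$. Hence
\begin{equation}\label{divG}
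\dv G(z)=-\tfrac\beta2N^2m(z)^2-\bigl(1-\tfrac\beta2\bigr)Nm'(z).
\end{equation}
The derivative of $m(w)$ in the direction $G(z)$ is
$-N^{-1}\tr G(z)G(w)^2$, and $\tr TG(z)=N^2g(z)$. It remains to use
regularity, extended by complex linearity, with $V=\Psi G(z)$.
\end{proof}

The terms of \eqref{loop} obey the elementary bounds
\begin{equation}\label{ward}
\frac{|m'(z)|}N\le\frac{|\Im m(z)|}{N|\Im z|},\qquad
\frac{|\tr G(z)G(w)^2|}{N^3}\le\frac{|\Im m(w)|}{N^2|\Im z||\Im w|}.
\end{equation}

The plan is now as follows. The ensemble enters \eqref{loop} only through the
forces $f_k$. If $f_k$ is a slowly varying function of $\lambda_k$, then near
a typical energy $g$ is a real affine function of $m$, and \eqref{loop} turns
into the loop equation of a sine process. So we have to show that the diagonal
entries of $T$ in the eigenbasis of $H$ do not oscillate. For a fixed matrix
in place of $T$ this follows by rotating pairs of eigenvectors. Such rotations
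are cheap when the eigenvalues are close, and the gain comes from the
divergence of $\int dx/|x|$. The actual $T$ depends on $X$, but it does so
polynomially. Each passage to a difference $F(X')-F(X)$ lowers the degree, and
we shall see that it leaves $X$ random enough. After $D$ steps only fixed
matrices remain. At the end we let $\tau\to0$.

\section{Proofs}

Constants $C,c$ do not depend on $N$ and may change from line to line. We use
Kolmogorov's weak type inequality: for a finite signed measure $\kappa$ and
$\eta\ne0$,
\begin{equation}\label{weak}
\operatorname{Leb}\Bigl\{u:\Bigl|\int\frac{d\kappa(\lambda)}{\lambda-u-i\eta}
\Bigr|>t\Bigr\}\le\frac{C|\kappa|(\R)}t .
\end{equation}

\begin{lemma}\label{cube}
For a $K$-regular pair, $y>0$ and $\eta\ge y/N$,
\[
\E\int_\R\bigl(|m(u+i\eta)|^3+|g(u+i\eta)|^{3/2}\bigr)\,du\le C(K,y).
\]
\end{lemma}

\begin{proof}
All functions are evaluated at $u+i\eta$. Put $a=\int|m|^3du$ and
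$b=N^{-1}\sum f_k^2$. Then $a\le\pi\eta^{-2}$ and $\E b\le K$. By the
Cauchy--Schwarz inequality, $|\Im g|^2\le\Im m\cdot\Im\tilde m$, where
$\tilde m$ is the Stieltjes transform of $N^{-1}\sum f_k^2\delta_{\lambda_k}$
and $\int\Im\tilde m\,du=\pi b$. H\"older's inequality and the M.~Riesz
theorem give
\begin{equation}\label{riesz}
\|g\|_{L^{3/2}}\le C\|\Im g\|_{L^{3/2}}\le Ca^{1/6}b^{1/2}.
\end{equation}
Take $\Psi=\bar m^2/|m|$ in \eqref{loop}; note that $m\neq0$. By
\eqref{ward},
\[
\E|m|^3\le C\,\E\bigl(|m||g|+|m|\Im m+\Im m\bigr).
\]
We integrate in $u$ and use $\int\Im m\,du=\pi$ and \eqref{riesz}. This
yields $\E a\le C\E(\sqrt{ab}+\sqrt a+1)$, whence $\E a\le C$. Finally,
\[
\E\int|g|^{3/2}du\le C(\E a)^{1/4}(\E b)^{3/4}\le C.\qedhere
\]
\end{proof}

The next lemma treats observables which do not depend on the matrix. Here and
below $\Theta$ is a random element of a standard Borel space, which plays the
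role of side information.

\begin{lemma}\label{const}
For $K,\varepsilon>0$ there is $\eta>0$ with the following property for all
large $N$. Let $H$ have a smooth positive conditional density given $\Theta$,
with $J(H|\Theta)\le KN^3$ and $\E|H|^2\le KN$. Let $A=A(\Theta)\in\HN$
satisfy $\|A\|\le1$. Then there are a random real function $\varphi$ and a
random matrix $B$ such that
\[
\Lip\varphi\le2/\eta,\qquad\|B\|_2\le1/\eta,\qquad
\E\|A-\varphi(H)-[H,B]\|_2^2\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $p$ be the conditional density and $T=\nabla\log p(H)$. The pair $(H,T)$
is $K$-regular. Write $A_{kl}=u_k^*Au_l$ and $T_{kl}=u_k^*Tu_l$. Given
$\Theta$ and the eigenvalues, the eigenbasis may be taken to have density
proportional to $p(H)$ with respect to Haar measure. For $k\ne l$ let
$\partial_{kl}$ be the derivative along the rotation with
$\partial_{kl}u_k=u_l$, $\partial_{kl}u_l=-u_k$. Then
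$\partial_{kl}\log p=2(\lambda_k-\lambda_l)\Re T_{kl}$. Put
\[
c_{kl}=(|\lambda_k-\lambda_l|+\eta)^{-1}.
\]
By the invariance of Haar measure and the Cauchy--Schwarz inequality, for real
functions $F_{kl}$ smooth in the eigenbasis,
\begin{equation}\label{rot}
\Bigl|\E\sum_{k\ne l}c_{kl}\,\partial_{kl}F_{kl}\Bigr|
\le2\Bigl(KN^3\,\E\sum_{k\ne l}F_{kl}^2\Bigr)^{1/2}.
\end{equation}

Fix $L\ge1$. Let $n_j$ be the number of eigenvalues within distance $\eta$ of
$\lambda_j$. Let $\chi_{jl}=1$ if $|\lambda_j-\lambda_l|\le\eta$ and
$n_j\le LN\eta$, and $\chi_{jl}=0$ otherwise. We choose
\[
F_{kl}=\Re\sum_{j\ne k,l}\chi_{jl}A_{kj}A_{jl}+(A_{ll}-A_{kk})\Re A_{kl}.
\]
The sum over $j$ is an entry of the product of two matrices, one of operator
norm at most $2$ and one of Euclidean norm at most $\sqrt N$. Hence
$\sum F_{kl}^2\le16N$. For $j\ne k,l$ we have $\partial_{kl}A_{kj}=A_{lj}$
and $\partial_{kl}A_{jl}=-A_{jk}$. Also
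$\partial_{kl}\Re A_{kl}=A_{ll}-A_{kk}$ and
$\partial_{kl}(A_{ll}-A_{kk})=-4\Re A_{kl}$. Therefore
\[
\partial_{kl}F_{kl}=\sum_{j\ne k,l}\chi_{jl}\bigl(|A_{jl}|^2-|A_{kj}|^2\bigr)
+(A_{ll}-A_{kk})^2-4(\Re A_{kl})^2 .
\]
Since $\sum_lc_{kl}\chi_{jl}\le LN$, the negative terms contribute at most
$LN^2+4N/\eta$ to the sum in \eqref{rot}. Allowing $k=j$ and $k=l$ in the
positive terms adds at most $2N/\eta$.

Now define
\[
\mathcal U(x)=\frac1N\sum_k\frac1{|x-\lambda_k|+\eta},\qquad
\varphi(x)=\frac1{N\mathcal U(x)}\sum_k\frac{A_{kk}}{|x-\lambda_k|+\eta},
\]
\[
e_l=(A_{ll}-\varphi(\lambda_l))^2+\sum_{j\ne l}\chi_{jl}|A_{jl}|^2\le5 .
\]
Then $\Lip\varphi\le2/\eta$. By \eqref{rot} and Jensen's inequality, for
$N\ge1/\eta$,
\begin{equation}\label{upper}
\E\,\frac1N\sum_l\mathcal U(\lambda_l)e_l\le CL .
\end{equation}
Here and in the rest of this proof $C$ depends on $K$ only.

The weight $\mathcal U$ is large at most eigenvalues. Indeed, let $\mu$ be the
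empirical spectral measure and $\mu_t(x)=\mu([x-t,x+t])$. Then
$\mathcal U(x)\ge\frac14\int_\eta^1\mu_t(x)t^{-2}dt$, and the Cauchy--Schwarz
inequality gives
\[
\frac1{\mathcal U(x)}\le\frac4{\log^2(1/\eta)}\int_\eta^1\frac{dt}{\mu_t(x)}.
\]
Covering $[-L,L]$ by intervals of length $t$ we see that
$\int_{-L}^Ld\mu/\mu_t\le3L/t$. Thus
$\int_{-L}^Ld\mu/\mathcal U\le12L/\log(1/\eta)$. Together with \eqref{upper},
$e_l\le\sqrt{5e_l}$ and $\E\mu(|x|>L)\le K/L^2$, this implies
\[
\E\,\frac1N\sum_le_l\le\frac{CL}{\sqrt{\log(1/\eta)}}+\frac{C}{L^2}.
\]

Next, $\sum_jn_j\le CN^2\eta\int(\Im m(u+i\eta))^2du$, and the expectation of
the integral is bounded by Lemma \ref{cube}. So the expected fraction of
indices with $n_j>LN\eta$ is at most $C/L$. Put
$B_{jl}=A_{jl}/(\lambda_j-\lambda_l)$ if $|\lambda_j-\lambda_l|>\eta$, and
$B_{jl}=0$ otherwise. The rows of $A$ have norm at most one, hence
\[
\|A-\varphi(H)-[H,B]\|_2^2\le\frac1N\sum_le_l
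+\frac1N\#\{j:n_j>LN\eta\}.
\]
It remains to choose first $L$ large and then $\eta$ small.
\end{proof}

To pass to polynomials we need a notion of randomness which survives
differencing. For a random vector $Y\in\EN$ write $Y_t=Y+\sqrt{t/N}\,W$ and
\[
\Delta_t(Y|\Theta)=h(Y_t|\Theta)-h(Y|\Theta)=\mathcal I(W;Y_t|\Theta),
\]
where $\mathcal I$ is mutual information. We call a sequence of pairs
$(Y,\Theta)$ \emph{diffuse} if $h(Y|\Theta)$ is finite and, for some constant
$C$,
\[
\E|Y|^2\le CN,\qquad\limsup_{N\to\infty}N^{-2}\Delta_t(Y|\Theta)\le Ct
\quad\text{for every }t\in(0,1].
\]

\begin{lemma}\label{ent}
Let $(Y,\Theta)$ be diffuse. Put $Z=Y+W_1/\sqrt N$, and let $Y'$ be a
conditionally independent copy of $Y$ given $(Z,\Theta)$. Then $Y$ remains
diffuse if $\Theta$ is replaced by any of the following:
\begin{enumerate}
\item[(a)] $(\Theta,\Theta')$, where $\Theta'$ takes $e^{o(N^2)}$ values;
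\item[(b)] $(\Theta,Z,Y')$;
\item[(c)] $(\Theta,a,a')$, where $a=Z-Y$ and $a'=Z-Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
All entropies are conditional on $\Theta$, and the formulas below also show
that they are finite. In case (a), $\Delta_t$ grows at most by the Shannon
entropy of $\Theta'$. In case (b) we may omit $Y'$, by conditional
independence. Then $\Delta_t$ grows by
\[
\mathcal I(W;Z|Y_t)\le h(Z-Y_t)-h(W_1/\sqrt N)=\tfrac n2\log(1+t)\le KN^2t .
\]
In case (c) the new value of $\Delta_t$ is $h(Z_t,a,a')-h(Z,a,a')$. The vector
$a$ is independent of $(Y,\Theta)$, and $(Z,a')$ has the same conditional law
as $(Z,a)$. Conditional independence and submodularity of entropy give,
respectively,
\begin{align*}
h(Z,a,a')&=2h(Z,a)-h(Z)=2h(Y)+2h(a)-h(Z),\\
h(Z_t,a,a')&\le2h(Z_t,a)-h(Z_t)=2h(Y_t)+2h(a)-h(Z_t).
\end{align*}
Since $h(Z_t)\ge h(Z)$, the value of $\Delta_t$ is at most doubled.
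\end{proof}

For $H\in\HN$ with simple spectrum, $A\in\HN$ and $\eta>0$ put
\[
\omega_\eta(A,H)=\inf_\varphi\Bigl\{\frac1N\sum_k
|u_k^*Au_k-\varphi(\lambda_k)|+\eta\Lip\varphi\Bigr\},
\]
where $\varphi$ runs over real Lipschitz functions. This is a seminorm in $A$,
and $\omega_\eta(A,H)\le\|A\|_1\le\|A\|_2$.

\begin{proposition}\label{que}
Let $(Y,\Theta)$ be diffuse. Let $\tilde H$ be a random matrix with simple
spectrum whose distance in operator norm from the $\HN$-component of $Y$ tends
to zero in probability. Let $F_\Theta:\EN\to\HN$ be a polynomial map of degree
at most $D$, with coefficients depending measurably on $\Theta$, such that
$\|F_\Theta(Y)\|_2$ is bounded in probability. Then for every sequence
$\eta_N\to0$
\[
\omega_{\eta_N}(F_\Theta(Y),\tilde H)\longrightarrow0
\quad\text{in probability}.
\]
\end{proposition}

\begin{proof}
We use induction on $D$. If $D=0$, then $F_\Theta=A(\Theta)$. Removing the
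eigenvalues of $A$ of modulus above $L$ changes it by at most $\|A\|_2^2/L$ in
the norm $\|\cdot\|_1$. So we may assume that $\|A\|\le1$. By de Bruijn's
identity, and since Fisher information decreases along the heat flow,
\[
J(Y_t|\Theta)\le\frac{2N}t\,\Delta_t(Y|\Theta)\le K'N^3
\quad\text{for }N\ge N_0(t),
\]
where $K'$ does not depend on $t\in(0,1]$. The same bound holds for the
$\HN$-component $H_t$ of $Y_t$. Given $\varepsilon>0$, Lemma \ref{const}
provides $\eta$, \emph{independent of $t$}, and a decomposition
\[
A=\varphi(H_t)+[H_t,B]+R,\qquad\E\|R\|_2^2\le\varepsilon .
\]
We have $\|\varphi(H_t)-\varphi(\tilde H)\|_2\le\Lip\varphi\,\|H_t-\tilde H\|_2$,
and $[\tilde H,B]$ has zero diagonal in the eigenbasis of $\tilde H$. Hence
\[
\omega_{\eta_N}(A,\tilde H)\le\|R\|_2+\frac4\eta\|H_t-\tilde H\|
+\frac{2\eta_N}\eta .
\]
With probability tending to one $\|H_t-\tilde H\|\le4\sqrt t$. Letting
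$N\to\infty$, then $t\to0$, and then $\varepsilon\to0$ settles the case $D=0$.

For $D\ge1$ enlarge the probability space by $Z$ and $Y'$ as in Lemma
\ref{ent}. Since $Y'=Y+a-a'$,
\[
F_\Theta(Y)=F_\Theta(Y')-\hat F(Y),\qquad
\hat F(x)=F_\Theta(x+a-a')-F_\Theta(x).
\]
The matrix $F_\Theta(Y')$ has the same law as $F_\Theta(Y)$, so both terms are
bounded in probability in the norm $\|\cdot\|_2$. The first term is a function
of $(\Theta,Z,Y')$, and it is covered by Lemma \ref{ent}(b) and the case
$D=0$. The map $\hat F$ has degree at most $D-1$, and its coefficients are
functions of $(\Theta,a,a')$. So the second term is covered by Lemma
\ref{ent}(c) and the induction hypothesis.
\end{proof}

From now on (H1) and (H2) are assumed.

\begin{lemma}\label{force}
For fixed $\tau>0$ and any $\eta_N\to0$ we have
$\omega_{\eta_N}(T^\tau/N,H^\tau)\to0$ in probability.
\end{lemma}

\begin{proof}
With probability tending to one $|N\tau^{-1/2}\Pi W|\le N^2$. By (H2) there is
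a random element $F_\Theta$ of $\mathcal F_N$ with
$|S_{\tau/N^2}-F_\Theta(X)|=o(N^{3/2})$ in probability. Put $Y=X+wW_0$, where
$0<w\le N^{-2}$ is so small that $\max_{F\in\mathcal F_N}|F(Y)-F(X)|\to0$ in
probability. If $r\ge1$ we can take $w=e^{-o(N)}$. By de Bruijn's identity and
Lemma \ref{smooth},
\[
\Delta_t(Y)\le\frac12\int_{w^2}^{w^2+t/N}\Bigl(KN^3+\frac r\sigma\Bigr)d\sigma
=\frac K2N^2t+o(N^2).
\]
By Lemma \ref{ent}(a) the pair $(Y,\Theta)$ is diffuse. The $\HN$-component of
$F_\Theta(Y)/N$ differs from $T^\tau/N$ by $o(1)$ in probability in the norm
$\|\cdot\|_2$, and $\E\|T^\tau/N\|_2^2\le C$. We conclude by Proposition
\ref{que} with $\tilde H=H^\tau$.
\end{proof}

Fix $I$ and $(\delta_N)$ as in \eqref{univ}. Let $u$ be uniform on $I$ and
independent of the matrices. Set
\[
z_0=u+i\delta_N,\qquad m_0=m(z_0),\qquad s(\zeta)=m(u+\zeta/N).
\]
Thus $s$ is a Nevanlinna function with representing measure $\Xi_N(u)$. We
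extend such functions to $\C\setminus\R$ by reflection and give them the
topology of locally uniform convergence. In this topology the representing
measure depends continuously on $s$, and $|s(\zeta)|\le C_\zeta|s(i)|$. By
\eqref{weak} the pairs $(s,m_0)$ are tight, whatever the law of the matrix.
The representing measure of any limit is again a point configuration.

We shall use the following result \cite[Theorem 1.5]{BH}. \emph{Let $s$ be a
random Nevanlinna function whose representing measure is a point
configuration, and let $s(\zeta)$ have moments of all orders. Put
$k(\zeta,\zeta')=\partial_{\zeta'}\frac{s(\zeta)-s(\zeta')}{\zeta-\zeta'}$.
Suppose that for all $p\ge1$ and all nonreal $\zeta_1,\dots,\zeta_p$}
\begin{multline}\label{BH}
\E\Bigl[\Bigl(s(\zeta_1)^2+1+\frac{2-\beta}\beta s'(\zeta_1)\Bigr)
\prod_{j\ge2}s(\zeta_j)\Bigr]\\
+\frac2\beta\,\E\sum_{j\ge2}k(\zeta_1,\zeta_j)\prod_{l\ne1,j}s(\zeta_l)=0 .
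\end{multline}
\emph{Then the configuration has the law of $\Sine_\beta(1/\pi)$.}

\begin{lemma}\label{limit}
Fix $\tau>0$ and let $(s,m_0)$ be any limit in law of the pairs built from
$H^\tau$. Conditionally on $m_0$, the representing measure of $s$ is
$\Sine_\beta(\Im m_0/\pi)$.
\end{lemma}

\begin{proof}
We first work at finite $N$. By Lemma \ref{force} with
$\eta_N=\delta_N^{1/4}$, with probability tending to one we have
$f_k=\varphi(\lambda_k)+e_k$, where $\Lip\varphi\le\delta_N^{-1/4}$ and
$N^{-1}\sum|e_k|=o(1)$. Let $\mu$ be the empirical spectral measure and
\[
b=\int\frac{\varphi(\lambda)-\varphi(u)}{\lambda-u}\,d\mu(\lambda).
\]
Let $z=u+\zeta_1/N$. For $w\in\{z,z_0,\bar z_0\}$,
\[
|g(w)-\varphi(u)m(w)-b|\le\Lip\varphi\,|w-u|
\Bigl|\frac{\Im m(w)}{\Im w}\Bigr|^{1/2}
+\Bigl|\frac1N\sum_k\frac{e_k}{\lambda_k-w}\Bigr| .
\]
The first term on the right is $O(\delta_N^{1/4}|m(w)|^{1/2})$. By
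\eqref{weak} both terms tend to zero in probability. Put
$\alpha=(m(z)-\bar m_0)/(m_0-\bar m_0)$, so that
$m(z)=\alpha m_0+(1-\alpha)\bar m_0$. On any event where $\alpha$ is bounded
we obtain
\begin{equation}\label{affine}
g(z)-\alpha g(z_0)-(1-\alpha)g(\bar z_0)\longrightarrow0
\end{equation}
in probability. By Lemma \ref{cube} the convergence holds in $L^1$ as well.

Let $\psi=\psi(m_0)$ be a $C^1$ function with compact support in the open
upper half-plane, and let $\Psi=\Psi(s(\zeta_1),\dots,s(\zeta_p))$ be a $C^1$
function with compact support. Apply \eqref{loop} at $z_0$ with the test
function $\psi\Psi\alpha$, and at $\bar z_0$ with $\psi\Psi(1-\alpha)$. Since
$N\delta_N\to\infty$, the terms estimated in \eqref{ward} tend to zero. With
\eqref{affine} this gives
\[
\E[\psi\Psi g(z)]=\tfrac\beta2\,
\E\bigl[\psi\Psi\bigl(\alpha m_0^2+(1-\alpha)\bar m_0^2\bigr)\bigr]+o(1).
\]
We insert this into \eqref{loop} at $z$ with the test function $\psi\Psi$. The
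derivatives of $\psi$ again contribute $o(1)$, and
\[
m(z)^2-\alpha m_0^2-(1-\alpha)\bar m_0^2=(m(z)-m_0)(m(z)-\bar m_0).
\]
What remains is the expectation of a bounded continuous function of $(s,m_0)$.
Hence the limit pair satisfies
\begin{multline}\label{micro}
\E\Bigl[\psi\Psi\Bigl(\tfrac\beta2(s(\zeta_1)-m_0)(s(\zeta_1)-\bar m_0)
+\bigl(1-\tfrac\beta2\bigr)s'(\zeta_1)\Bigr)\\
+\psi\sum_j\bigl(\partial_j\Psi\,k(\zeta_1,\zeta_j)
+\bar\partial_j\Psi\,k(\zeta_1,\bar\zeta_j)\bigr)\Bigr]=0 .
\end{multline}
By continuity it suffices to consider countably many $\Psi$ and $\zeta_j$.
Since $\psi$ is arbitrary, \eqref{micro} with $\psi=1$ holds for the
conditional law of $s$, for almost every value $m_0=x+iy$ with $y>0$.
Replacing $s$ by $\zeta\mapsto(s(\zeta/y)-x)/y$, which dilates the
configuration by $y$, we reduce to the case $m_0=i$.

To bound the moments take $p=1$, $\zeta_1=i$, $s=s(i)$ and
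\[
\Psi=\bar s^2\theta,\qquad
\theta=(1+|s|^2)^q(1+\varepsilon|s|^2)^{-q-2},\qquad0<\varepsilon<1 .
\]
This function is admissible by dominated convergence, because $|s'(i)|$ and
$|k(i,\pm i)|$ are at most $|s|$. Its gradient is at most $C_q|s|\theta$. So
\eqref{micro} gives $\E|s|^4\theta\le C_q\E(|s|^2+|s|^3)\theta$, and
therefore $\E|s|^4\theta\le C'_q$, uniformly in $\varepsilon$. Letting
$\varepsilon\to0$ we see that all moments are finite. Consequently
\eqref{micro} extends to polynomials $\Psi$, which yields \eqref{BH}. This
proves the lemma on the event $\Im m_0>0$.

It remains to show that the configuration is empty when $\Im m_0=0$. We return
to finite $N$. If $u$ lies in an interval $I'$ of length $\delta_N$, the
Poisson formula gives
\[
\Im m(u+i\delta_N)\ge\frac c{\delta_N}\int_{I'}\Im m(u'+i/N)\,du' .
\]
Summing over intervals that cover $I$ we get $\E[\Im s(i)/\Im m_0]\le C$.
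Hence the limit satisfies $\E[\Im s(i)/(\Im m_0+\varepsilon)]\le C$ for all
$\varepsilon>0$. Thus $\Im s(i)=0$ almost surely on the event $\Im m_0=0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
We first remove the smoothing. Realize $H^\tau$ as $H+\mathcal B_\tau/N$,
where $\mathcal B$ is a standard Brownian motion in $\HN$. Let $m=m(z)$ be the
Stieltjes transform of $H^\tau$ at a point with $N\Im z\ge y>0$. It\^o's
formula and the derivative of \eqref{divG} in $z$ give
\[
dm=-\frac{\tr(G^2\,d\mathcal B)}{N^2}
+\Bigl(\frac\beta2\,\frac{mm'}N+\frac{2-\beta}4\,\frac{m''}{N^2}\Bigr)d\tau .
\]
The drift is at most $C_y(|m|+|m|^2)$, and the quadratic variation grows at a
rate at most $y^{-3}|m|$. For $z=z_0$ or $z=u+\zeta/N$ the initial value of
$m$ is tight, by \eqref{weak}. Stopping when $|m|$ has grown by one, we find
that the increment of $m$ over $[0,\tau]$ tends to zero in probability as
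$\tau\to0$, uniformly in $N$.

It follows that every limit law of $(s,m_0)$ for $H$ is a weak limit, as
$\tau\to0$, of limit laws for $H^\tau$. The property stated in Lemma
\ref{limit} is closed under weak limits, because $\bar\Phi$ is continuous. So
it holds for $H$ as well.

Now let $\Phi_\ell$ be the average of $\Phi$ over the translations of a
configuration by $-x$, $0\le x\le\ell$. Replacing $\Phi$ by $\Phi_\ell$ in the
first term of \eqref{univ} changes the integral by $O(\ell/N)$. Along any
subsequence on which $(s,m_0)$ converges, the upper limit of the expected
modulus of the integral is therefore at most
\[
|I|\cdot\E\bigl|\Phi_\ell(\Sine_\beta(\varrho))-\bar\Phi(\varrho)\bigr|,
\qquad\varrho=\Im m_0/\pi .
\]
The sine processes are ergodic under translations, so this tends to zero as
$\ell\to\infty$. By tightness, \eqref{univ} follows.

Finally, suppose that the empirical spectral measure of $H$ has a nonrandom
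limit. That of $H^1$ has the same limit. By Lemma \ref{cube} and Fatou's lemma
the Poisson integrals of this limit are bounded in $L^3$, so it has a density
$\rho\in L^3$. If $\delta_N\to0$ slowly enough, then $\rho_N(u)\to\rho(u)$ in
probability for uniform $u\in I$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Put $Q_i=N^{-1}\tr p_i(X)-c_{N,i}$. For $\theta\in\R^r$ the gradient of
$\sum\theta_iQ_i$ is $N^{-1}(R_{\theta,j}(X))_{j\le d}$, where the
$R_{\theta,j}$ are the cyclic derivatives of $\sum\theta_ip_i$. Let
\begin{gather*}
\vartheta(X)=\min_{|\theta|=1}\sum_j\|R_{\theta,j}(X)\|_1,\qquad
\Omega=\Bigl\{\sum_j\|X_j\|_D^D\le1+\sup_Nc_{N,1}\Bigr\},\\
\Omega_\kappa=\Omega\cap\{\vartheta\le\kappa\}.
\end{gather*}
We claim that for every $K'$ there is $\kappa>0$ such that, for large $N$,
\begin{equation}\label{small}
\vol\Omega_\kappa\le e^{-K'N^2}N^{-n/2}.
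\end{equation}
This is a matrix version of the absence of algebraic relations in free
probability; compare \cite{MSW}.

On $\Omega$ the density of $W/\sqrt N$ is at least $e^{-CN^2}N^{n/2}$. By
H\"older's inequality the map $\theta\mapsto R_{\theta,j}(X)$ is Lipschitz in
the norm $\|\cdot\|_1$, uniformly on $\Omega$. By compactness of the unit
sphere it is therefore enough to show, for a fixed noncommutative polynomial
$R\ne0$, that
\[
\pi_\kappa=\Prob\bigl(\|R(W/\sqrt N)\|_1\le\kappa\bigr)\le(C\kappa)^{cN^2}.
\]
For constant $R$ this is clear. Otherwise let $a\,x_{i_1}\cdots x_{i_k}$ be a
term of top degree. Choose disjoint index sets $I_0,\dots,I_k$ of size
$\ell=\lfloor N/(k+1)\rfloor$, and let $\xi_j$ be the $(I_{j-1},I_j)$ block of
the $i_j$-th Gaussian matrix. Let $\xi_j'$ be independent copies of these
blocks. Choosing $\xi_j$ or $\xi'_j$ for each $j$ produces $2^k$ values of
$R$. By $k$ applications of the Cauchy--Schwarz inequality, all of them have
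norm at most $\kappa$ with probability at least $\pi_\kappa^{2^k}$.

The $(I_0,I_k)$ block of the alternating sum of these values is
$\pm a\prod_j(\xi_j-\xi_j')$. So on this event at least $\ell/2$ singular
values of the product are at most $C\kappa$. Hence one of the factors has at
least $\ell/2k$ singular values not exceeding $(C\kappa)^{1/k}$. By Szarek's
estimate \cite{Sz}, the $j$-th smallest singular value of a square matrix of
order $\ell$ with independent Gaussian entries of variance $1/\ell$ is below
$tj/\ell$ with probability at most $(Ct)^{j^2}$. We take $j=\lfloor\ell/2k\rfloor$
and obtain the bound on $\pi_\kappa$, and with it \eqref{small}.

Next we transfer \eqref{small} to $M$. By the Cauchy--Binet formula, the area
formula and B\'ezout's theorem, $\vol(M\cap\Omega_\kappa)$ is at most $D^r$
times the sum of the volumes of the projections of $M\cap\Omega_\kappa$ onto
the coordinate planes of codimension $r$. In particular $\vol M<\infty$. On
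$\Omega$ the operator norms are at most $CN^{1/D}$, so a point of
$M\cap\Omega_\kappa$ stays in $\Omega_{2\kappa}$ when it is moved by at most
$N^{-C}$. Hence $\vol(M\cap\Omega_\kappa)\le N^C\vol\Omega_{2\kappa}$. In view
of the lower bound on $\vol M$ we can fix $\kappa>0$ so that
$\Prob(\vartheta(X)\le2\kappa)\le e^{-N^2}$.

Put $\chi=\min(1,(\vartheta/\kappa-1)_+)$. This function is $N^C$-Lipschitz
and has compact support in $M$, since $\vartheta=0$ at singular points.
Reweighting the law of $X$ by $\chi^2$ changes it by $o(1)$ in total
variation. For the new law the identity in (H1) holds with
$S=\mathbf h+2\nabla_M\chi/\chi$. The second term vanishes with probability
tending to one, and its second moment is at most $N^Ce^{-N^2}$.

On the support of $\chi$ the least singular value of $(\nabla Q_i)$ is at
least $\kappa/\sqrt{dN}$. Furthermore,
\[
\langle\mathbf h,\nabla Q_i\rangle=-\tr Q_i''+\tr(\Pi Q_i''),
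\]
where $Q_i''$ is the Hessian. The Laplacian $N\tr Q_i''$ is a linear
combination, with bounded coefficients, of products of at most two traces of
total degree at most $D-2$. So $|\tr Q_i''|\le CN$ on $M$, by H\"older's
inequality. Also $\|Q_i''\|\le CN^{-1}N^{(D-2)/D}\le C$. Hence
$|\mathbf h|\le CN^{3/2}$ on the support of $\chi$. As $|X|^2\le CN$ on $M$,
this proves (H1). Property (H2) follows by rounding, as in Section 2 with
$P=0$. These two properties are all that the proof of the Theorem used.
\end{proof}

\end{document}
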